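\documentclass[11pt,reqno]{article}
\usepackage[text={155mm,240mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\f}{\mathfrak f}
\newcommand{\rr}{\mathfrak r}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\RR}{\mathscr R}
\newcommand{\PP}{\mathscr P}
\newcommand{\UU}{\mathscr U}
\newcommand{\BB}{\mathscr B}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Fil}{Fil}
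\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Poisson limits, deformation quantization, and\\ derived equivalences of enveloping algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Tikaradze's conjecture that two finite dimensional complex Lie algebras with derived equivalent enveloping algebras are isomorphic. We show that a derived equivalence is a Morita equivalence on representations of generic highest weight, and compute its Poisson limit. The Lie bracket is then recovered by projecting Hochschild cochains to vector fields on the Koszul dual.
\end{abstract}

\section{Introduction}

In this paper we show that a finite dimensional complex Lie algebra can be recovered from the derived category of its representations.

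The enveloping algebra $U(\g)$ of such a Lie algebra is the deformation quantization of the linear Poisson structure on $S(\g)$. Bergman \cite[p.~187]{Bergman} asked whether the associative algebra $U(\g)$ determines $\g$. Invariants and low dimensional cases were studied in \cite{RU,VSU}, and Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW} gave a positive answer for nilpotent Lie algebras.

Tikaradze \cite[Conjecture 1]{T2} conjectured the stronger statement that the derived category of $U(\g)$ determines $\g$. Using reduction modulo large primes, he proved this in \cite{T1} for a class containing the Frobenius Lie algebras. In \cite{T2} he recovered $\g$ modulo its center for a class of algebraic Lie algebras. Both arguments need a description of the center of $U(\g)$ in characteristic $p$.

A derived equivalence need not send modules to modules, even up to a shift. For example, $U(\mathfrak{sl}_2)$ is Calabi-Yau of dimension $3$, and each finite dimensional simple module is a spherical object. The associated twist \cite{ST} shifts this module and fixes all the other finite dimensional simple modules. So we first have to find out what survives a derived equivalence.

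Write $\g=\s_0\oplus\g_1$, where $\s_0$ is the largest semisimple ideal. Let $\m$ be the largest nilpotent ideal, $\rr=\g_1/\m$ the reductive quotient, and $J=\m U(\g_1)$. The algebra $U(\g_1)/J^N$ has a local artinian ring of fractions, which we denote by $Q_N(\g)$.

\begin{theorem}\label{thm:first}
Suppose $U(\g)$ and $U(\g')$ are derived equivalent. Then $\s_0\cong\s_0'$, and $Q_N(\g)\cong Q_N(\g')$ for all $N$.
\end{theorem}

The ring $Q_N(\g)$ only sees generic highest weights $\lambda$. In general it has no augmentation, and its isomorphisms may depend rationally on $\lambda$. As $\lambda\to\infty$, however, it degenerates to a Poisson algebra, and this limit turns out to be rigid.

\begin{theorem}\label{thm:second}
Suppose $Q_N(\g)\cong Q_N(\g')$, where $N$ is large compared with $\dim\g$ and $\dim\g'$. Then there are an isomorphism $\rr\cong\rr'$ and filtrations of $\m$ and $\m'$ such that $\gr\m\cong\gr\m'$ as graded Lie algebras with semisimple $\rr$-action.
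\end{theorem}

The step that removes the symbol $\gr$ can be phrased in the language of Chen, Chen, Eshmatov and Yang \cite{CCEY}. They identify the Poisson cochains of a polynomial algebra with those of its Koszul dual by
$$
x_i\mapsto\partial/\partial\xi_i,\qquad \partial/\partial x_i\mapsto\xi_i,
$$
regard the structures to be compared as Maurer-Cartan elements, and carry the comparison through deformation quantization. Their brackets are quadratic. For a linear bracket, the same substitution gives the Chevalley-Eilenberg differential on $\mathbf\Lambda(\g^*)$. The vector fields on $\mathbf\Lambda(\g^*)$, which control the deformations of $\g$, then form a direct summand of the Poisson complex, so that
\begin{equation}\label{summand}
\mathrm{HH}^\bullet(U(\g))\cong\mathrm{HP}^\bullet(S(\g))=\mathrm H^\bullet(\g,\g)\oplus\bigoplus_{k\ne1}\mathrm H^\bullet(\g,S^k\g).
\end{equation}
A retraction of this kind is also the basis of \cite{CPRW}, from which we take the device of projecting the logarithm of a gauge equivalence. We construct a version of the projection that only involves representations of large highest weight. This gives the conjecture:

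\begin{theorem}\label{thm:third}
Let $\g$ and $\g'$ be finite dimensional complex Lie algebras. If the bounded derived categories of $U(\g)$-modules and $U(\g')$-modules are equivalent as $\C$-linear triangulated categories, then $\g\cong\g'$.
\end{theorem}

The paper is arranged as follows. In \S\ref{sect:pre} we recall some facts on blocks and bimodules, and in \S\ref{sect:derived} we prove Theorem \ref{thm:first}. In \S\ref{sect:limit} we construct the Poisson limit, and in \S\ref{sect:rigid} we prove Theorem \ref{thm:second}. Theorem \ref{thm:third} is proved in \S\ref{sect:quant}.

\begin{convention}
The ground field is $\C$. Objects attached to $\g'$ carry a prime. We write $U=U(\g)$, $U_N=U(\g_1)/J^N$, $B=U_1=U(\rr)$ and $V=\m/[\m,\m]$. The center of $B$ is $Z$, and the fraction fields of $B$ and $Z$ are $Q$ and $K$. For $\rr$, we denote by $\z$ the center, by $\h$ a Cartan subalgebra, by $W$ the Weyl group, by $e_\alpha$ root vectors with coroots $h_\alpha=[e_\alpha,e_{-\alpha}]$, and by $L_\lambda$ the simple module of highest weight $\lambda$. The weights of $V$ generate a group $\Lambda\subset\h^*$, and $T=\Hom(\Lambda,\C^*)$.
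\end{convention}

\section{Preliminaries on enveloping algebras}\label{sect:pre}

Our general references are \cite{Dixmier,MR}. Recall that $K$ is the center of $Q$, and that every nonzero ideal of $B$ meets $Z$. The quotients $J^i/J^{i+1}$ are free over $B$ on both sides. So by Small's theorem $U_N$ has a local artinian ring of fractions $Q_N$, with residue field $Q$.

\begin{lemma}\label{lem:faithful}
The semisimplification of $V$ is a faithful $\rr$-module. Hence $\Lambda$ spans $\h^*$ and contains the roots.
\end{lemma}

\begin{proof}
The kernel is the sum of a central and a semisimple ideal, and its preimage in $\g_1$ acts nilpotently on $\m$. An element of the central part lifts to an ad-nilpotent element of the radical, which lies in $\m$. The semisimple part lifts to an ideal of a Levi subalgebra acting trivially on the radical, that is, to a semisimple ideal of $\g_1$. So both parts vanish.
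\end{proof}

A {\it block} is a class of finite dimensional simple $U$-modules under the equivalence relation generated by $\Ext^\bullet_U\ne0$. We use the following vanishing twice:
\begin{equation}\label{vanishing}
\parbox{12cm}{if some $t\in\m$ acts by a scalar $a$ on $Y_1$ and $t-a$ is invertible on $Y_2$, then $\Ext^\bullet_U(Y_1,Y_2)=\Ext^\bullet_U(Y_2,Y_1)=0$.}
\end{equation}
Indeed, $t$ acts on the cochains of $\m$ with values in $\Hom(Y_1,Y_2)$ or $\Hom(Y_2,Y_1)$ by an invertible, null-homotopic operator, and the Hochschild-Serre spectral sequence applies.

\begin{lemma}\label{lem:blocks}
After twisting by a character of $\g$, a block consists of modules $E\otimes L_\lambda$, where $E$ is a fixed simple $\s_0$-module. All sufficiently dominant $\lambda$ in some coset of $\Lambda$ occur.
\end{lemma}

\begin{proof}
A finite dimensional simple module factors through the reductive algebra $\g/[\g,\rad\g]$, in which the image of $\m$ is central. So $\m$ acts by a character that extends to $\g$. This character is constant on a block by \eqref{vanishing}, and $E$ is constant because it is determined by its central character.

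Non-isomorphic simple $\rr$-modules $L_1,L_2$ of finite dimension have $\Ext^\bullet_{\rr}(L_1,L_2)=0$. Hence $\Ext^1_{\g_1}(L_1,L_2)=\Hom_\rr(V\otimes L_1,L_2)$, and every composition factor of $V\otimes L_1$ lies in the block of $L_1$. By Lemma \ref{lem:faithful} the block contains arbitrarily dominant weights. For very dominant $\lambda$, the factors of $V\otimes L_\lambda$ are the $L_{\lambda+\nu}$ with $\nu$ a weight of $V$. The steps $\pm\nu$ connect all sufficiently dominant weights of the coset.
\end{proof}

When a block is fixed, we regard a $U_N$-module $Y$ as the $U$-module $E\otimes Y$, and omit $E$ from the notation.

A statement holds for {\it generic} finite dimensional $U_N$-modules if there is $0\ne z\in Z$ such that it holds whenever $z$ is invertible on all composition factors. By Lemma \ref{lem:blocks} the block contains generic modules, whatever $z$ is. A bimodule is {\it finite} if it is finitely generated on both sides.

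\begin{lemma}\label{lem:negligible}
Let $H$ be a finite $(U',U_N)$-bimodule.
\begin{enumerate}
\item[$(1)$] $H\otimes_{U_N}Q_N=0$ if and only if $\mathrm{GKdim}\,H<\dim\rr$. We then call $H$ {\rm negligible}.
\item[$(2)$] If $H$ is negligible, then for each $i$ we have $\Tor_i^{U_N}(H,Y)=0$ for generic $Y$.
\item[$(3)$] If $N=1$ and $H$ is not negligible, then $H\otimes_BL\ne0$ for generic simple $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Gelfand-Kirillov dimension of a finite bimodule is the same on both sides, and equals that of either ring modulo the annihilator \cite[5.3, 5.4]{KL}. Filtering by the $HJ^i$ reduces (1) to $N=1$. There both conditions say that the right annihilator is nonzero. It then meets $Z$, which gives (2) for $N=1$.

For general $N$, the finite bimodule $\Tor^{U_N}_j(H,B)$ is, as a left module, a subquotient of a finite sum of copies of $H$. So it is negligible, and (2) follows from $H\otimes^{\mathbf L}_{U_N}L=(H\otimes^{\mathbf L}_{U_N}B)\otimes_B^{\mathbf L}L$.

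In (3), the images of all $B$-linear maps $H\to B$ span a nonzero ideal, which acts nontrivially on generic $L$.
\end{proof}

\section{Derived equivalences and generic modules}\label{sect:derived}

By Rickard \cite{Rickard}, we may assume that the equivalence is $F=\mathcal T\otimes_U^{\mathbf L}-$, where $\mathcal T$ is a complex of bimodules, perfect on both sides. Its inverse has the same form, and it induces an isomorphism of centers. Thus $F$ preserves complexes with finite dimensional cohomology and matches the blocks. Since $K_0(U)=K_0(U')=\mathbb Z$, it preserves Euler characteristics up to sign.

The next lemma is the argument used for local rings in \cite{RZ,Yekutieli}.

\begin{lemma}\label{lem:local}
Let $C$ be a bounded complex whose cohomology modules are finite iterated extensions of one module $Y$. If $C$ has no negative self-extensions and $\End(C)$ is a division ring, then $C$ is a shift of $Y$.
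\end{lemma}

\begin{proof}
Let $H^a$ and $H^b$ be the lowest and highest cohomology. A nonzero composite $H^b\twoheadrightarrow Y\hookrightarrow H^a$ gives a nonzero map $C\to C[a-b]$. So $a=b$, and the composite is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
(1) We first recover $\s_0$. A central element of $U$ defines a function on the set of blocks. This function is polynomial in the highest weight and, by Lemma \ref{lem:blocks}, invariant under translation by $\Lambda$. So it is a polynomial in the central character of $E$ and the character of $\m$. It takes countably many values exactly when it does not depend on the latter.

Thus $F$ identifies the centers $Z_0$ and $Z_0'$ of $U(\s_0)$ and $U(\s_0')$, together with the central characters of their finite dimensional modules. It also preserves $\dim E$, which generates the group of Euler characteristics of complexes with the given generalized $Z_0$-character. By Weyl's formula, the discriminants $\prod h_\alpha^2$ of $\s_0$ and $\s_0'$ agree up to a scalar.

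The duals $\h_0^*$ and $\h_0'^*$ of the Cartan subalgebras are Galois covers of $\operatorname{Spec}Z_0$, ramified with index two exactly along the discriminant. By Abhyankar's lemma and purity, the normalization of a component of their fiber product is finite \'etale over each. As affine space is simply connected, $\C[\h_0^*]\cong\C[\h_0'^*]$ over $Z_0$. Factoring the discriminant shows that the coroots correspond up to scalars. Over the finite dimensional central characters, each coroot takes exactly the nonzero integer values, so the scalars are $\pm1$. Hence $\s_0\cong\s_0'$.

(2) Take the block of the trivial module and its image under $F$, normalized as in Lemma \ref{lem:blocks}. The cohomology of $F(B)$ consists of finite $(U',B)$-bimodules, and $F(Q)=F(B)\otimes_BQ$. So each composition factor of the bimodule $\mathrm H^\bullet F(Q)$ is $H\otimes_BQ$, with $H$ finite and torsion free over $B$. We claim that $H$ is a $B'$-module.

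Let $I'$ be the ideal generated by $[\g',\rad\g']$ and the annihilator of $E'$ in $U(\s_0')$. The center of $U$ acts on $B$ by scalars, so $Z_0'$ acts on $H$ as it does on $E'$. Hence $I'$ acts nilpotently on the finite dimensional modules $H\otimes_BL$. By Lemma \ref{lem:negligible}, $H/I'H$ is not negligible. Since $H\otimes_BQ$ is simple, $I'H=0$.

Each $t\in\m'$ now acts on $H\otimes_BQ$ by a bimodule endomorphism, so it is zero or invertible. As $F(Q)$ is indecomposable, \eqref{vanishing} shows that $\m'$ kills either all the composition factors or none. Let $H^b$ be the highest non-negligible cohomology of $F(B)$. For generic $L$ in the block, $H^b\otimes_BL=\mathrm H^bF(L)$ is nonzero and $\m'$ acts nilpotently on it. So $H^b/\m'H^b$ is not negligible, and $\m'$ kills some factor. This proves the claim.

It follows that $\dim\rr=\mathrm{GKdim}\,H\le\dim\rr'$, and equality holds by symmetry. Therefore $H$ is also torsion free over $B'$, and $H\otimes_BQ=Q'\otimes_{B'}H$ is finite dimensional over $Q'$. By Lemma \ref{lem:local}, after shifting $F$ we have $F(Q)\cong Q'$.

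So $F$ is an exact equivalence between the categories of iterated extensions of $Q$ and of $Q'$. The objects of Loewy length at most $N$ are the finitely generated modules over $Q_N$ and $Q_N'$. Comparing projective covers of the simple object gives $F(Q_N)\cong Q_N'$, and hence an isomorphism of rings.
\end{proof}

From now on we identify $Q_N=F(Q_N)=Q_N'$. In particular $Q=Q'$, $K=K'$ and $V\otimes Q=V'\otimes Q$. This identification controls $F$ on generic modules.

\begin{proposition}\label{prop:generic}
\begin{enumerate}
\item[$(1)$] For generic simple $L$, the complex $F(L)$ is the simple $B'$-module whose central character corresponds to that of $L$ under $K=K'$. On generic $B$-modules, $F$ commutes with any given element of $Z\cap Z'$.
\item[$(2)$] If $I\subset U_N$ and $I'\subset U_N'$ are ideals with $IQ_N=I'Q_N$, then $F(IY)=I'F(Y)$ for generic $Y$.
\item[$(3)$] Let $V^i$ and $V'^i$ be flags of submodules with $V^i\otimes Q=V'^i\otimes Q$. Then there are natural isomorphisms $F(\gr V\otimes L)\cong\gr V'\otimes F(L)$ for generic $B$-modules $L$, compatible with the actions of $\m$ and $\m'$ on generic $U_N$-modules. Their iterates commute with any given bimodule map between tensor powers of $\gr V\otimes Q$ whose matrix is defined over $BK$ in terms of $V$, and over $B'K$ in terms of $V'$.
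\end{enumerate}
\end{proposition}

\begin{proof}
Let $P$ be the image of $\mathrm H^0F(U_N)$ in $Q_N$, and $P_1$ its image in $Q$. Up to negligible bimodules, $F(U_N)=P$ and $F(B)=P_1$. For generic simple $L$, Lemma \ref{lem:negligible} gives $F(L)=P_1\otimes^{\mathbf L}_BL$ and $P_1\otimes_BL\neq0$. Since $K$ is central in $Q$, all cohomology of $F(L)$ has the stated central character, and Lemma \ref{lem:local} applies. Thus on generic modules $F$ is exact and equal to $P\otimes_{U_N}-$. This proves (1).

The bimodules $PI$ and $I'P$ agree up to negligible ones, which gives (2). Let $J_i\supset J^2$ be the ideal with $J_i/J^2=V^i\otimes B$. Then, up to negligible bimodules,
$$
P_1\otimes_B(J_i/J_{i+1})=PJ_i/PJ_{i+1}=J_i'P/J_{i+1}'P=(J_i'/J_{i+1}')\otimes_{B'}P_1 .
$$
Tensoring with $L$ gives the isomorphisms in (3). The last identity in (3) holds over $Q$. After clearing denominators its defect therefore has negligible image, and vanishes on generic $L$.
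\end{proof}

\section{Bimodules and their Poisson limits}\label{sect:limit}

In this section we pass to the limit $\lambda\to\infty$. The algebras $\RR$ below are a form of Mickelsson's reduction algebras \cite{Mickelsson}, and their limit involves the classical dynamical $r$-matrix of \cite{EV}.

\subsection{Weight decomposition}

Identify $Z=\C[\h^*]^W$. Let $\LL=\C(\h^*)$, filtered by degree, and put $D=Q\otimes_K\LL$. By Kostant \cite{K63}, $B$ is filtered free over $Z$. So $\gr(B\otimes_Z\LL)$ is a domain of rational functions on the variety of pairs $(\xi,\lambda)$, where $\lambda\in\h^*$ is regular and $\xi\in\rr^*$ is conjugate to $\lambda$. Hence $D$ is a skew field with center $\LL$, and has an integer valued degree function $v$ with $\gr D$ commutative. The class of an element in $\gr$ is its {\it symbol}.

A finite dimensional $\rr$-module $X$ gives a $Q$-bimodule $X_Q=X\otimes Q=Q\otimes X$, in which $\rr$ acts on $X$ by commutators. Suppose $X$ is semisimple with weights in $\Lambda$, and put $X_D=X\otimes D$. By another theorem of Kostant (\cite{K75}, \cite[Theorem 2.5]{BG}),
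$$
X_D=\bigoplus_\mu(X_D)_\mu,\qquad zy=y\,z(\lambda+\mu)\quad\text{for }z\in Z,\ y\in(X_D)_\mu,
$$
where $\mu$ runs over the weights of $X$. Using this formula for all $z\in\LL$ makes $X_D$ a $D$-bimodule, and $X_D\otimes_DY_D=(X\otimes Y)_D$. We extend $v$ by placing $X$ in degree zero.

Let $C$ be the Casimir of a nondegenerate invariant form. The operator $y\mapsto Cy-yC$ has degree one and symbol $2\xi$, and its eigenvalues have the distinct leading terms $2(\lambda,\mu)$. By Lagrange interpolation, the projections onto the $(X_D)_\mu$ do not raise $v$, and their symbols are the spectral projections of $\xi$. In particular $(X_D)_\mu$ has dimension $\dim X_\mu$ on both sides, and the two actions of $D$ agree on symbols.

\begin{lemma}\label{lem:structure}
There is an action $\sigma$ of $\Lambda$ on $D$, preserving $v$ and trivial on $\gr D$, with the following property. Put
$$
\RR_\mu(X)=\{y\in(X_D)_\mu\mid dy=y\sigma_\mu(d)\text{ for all }d\in D\}.
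$$
There is a linear map $a\mapsto\tilde a$ inducing degree preserving isomorphisms $X_\mu\otimes\LL\cong\RR_\mu(X)$ and $X_\mu\otimes D\cong(X_D)_\mu$. Each $\tilde a$ commutes with the positive root vectors, and its symbol equals $a$ at $\xi=\lambda$.
\end{lemma}

\begin{proof}
For dominant $\nu$, let $t_\nu\in(L_\nu)_D$ be the $\nu$-component of a highest weight vector $x_\nu$. It spans this component on both sides, so $dt_\nu=t_\nu\sigma_\nu(d)$ defines an automorphism, trivial on symbols. The Cartan embedding $L_{\nu+\nu'}\subset L_\nu\otimes L_{\nu'}$ sends $t_{\nu+\nu'}$ to $t_\nu\otimes t_{\nu'}$. So $\sigma$ extends to an action of $\Lambda$.

Take $\nu$ very dominant. For $a\in X_\mu$ there is a unique highest weight vector in $L_\nu\otimes X$ of weight $\nu+\mu$ with leading term $x_\nu\otimes a$ \cite{PRV}. Write its $(\nu,\mu)$-component as $t_\nu\otimes\tilde a$. This is the image of $t_{\nu+\mu}$ under a bimodule map, so $\tilde a$ lies in $\RR_\mu(X)$ and commutes with the positive root vectors. It has degree zero, and its symbol at $\xi=\lambda$ is $a$. A basis of $X_\mu$ thus gives elements with independent symbols. They span $\RR_\mu(X)$ over $\LL$ because $\LL$ is the center of $D$.
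\end{proof}

Thus a bimodule endomorphism of $X_D$ is a matrix in $\End_T(X)\otimes\LL$. By \cite{K63}, $(\End X\otimes B)^\rr$ has a $Z$-basis whose symbols at any regular $\lambda$ form a basis of $\End_T(X)$. Counting dimensions, we get
\begin{equation}\label{family}
\End_{Q\text{-}Q}(X_Q)=(\End X\otimes B)^\rr\otimes_ZK .
\end{equation}
The degree of such an endomorphism and its symbol at $\xi=\lambda$ are the degree and the leading term of its matrix.

Let $\f$ be a Lie algebra on which $\rr$ acts semisimply by derivations, with weights in $\Lambda$. The Poisson bracket of $S(\rr\ltimes\f)$ extends uniquely to $S(\f)\otimes\gr D$.

\begin{lemma}\label{lem:dirac}
The symbols of $\bigoplus_\mu\RR_\mu(S(\f))$ form a Poisson subalgebra. Evaluation at $\xi=\lambda$ identifies it with $S(\f)\otimes\gr\LL$, with the bracket
\begin{equation}\label{dirac}
\{h,a\}=\mu(h)a,\qquad \{a,b\}=[a,b]+\sum_{\alpha}\frac{(e_{-\alpha}a)(e_\alpha b)}{h_\alpha}
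\end{equation}
for $h\in\h$, $a\in\f_\mu$, $b\in\f$. The sum is over all roots.
\end{lemma}

\begin{proof}
The bracket is the sum of the symbol of the commutator in $S(\f)_D$ and an $\rr$-equivariant operation on $S(\f)$. Both preserve the given subspace. Invariance under $e_\alpha$, $\alpha>0$, shows that to first order along $\xi=\lambda$
$$
\tilde a=a-\sum_{\alpha>0}\frac{(e_\alpha a)\,e_{-\alpha}}{h_\alpha}+(\text{multiples of the }e_\alpha,\ \alpha>0).
$$
The last terms do not contribute to a bracket with an invariant function, and the others give \eqref{dirac}.
\end{proof}

We denote by $\PP(\f)$ the algebra $S(\f)\otimes\LL$ with this bracket. Given a skew biadditive form $\omega:\Lambda\times\Lambda\to\LL$, we obtain $\PP_\omega(\f)$ by adding $\omega(\mu,\nu)ab$ to the bracket of elements of weights $\mu$ and $\nu$. A module such as $V$ is regarded as an abelian Lie algebra.

\subsection{Two presentations of one bimodule}

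\begin{definition}
A {\it pair of presentations} consists of identifications $Q=Q'$ and $V_Q=V'_Q=:M$, where the semisimplifications of $V$ and $V'$ are faithful, such that $V'$ generates a nilpotent Lie algebra in $S(V)_Q$ and $V$ generates a nilpotent Lie algebra in $S(V')_Q$.
\end{definition}

An isomorphism $Q_N\cong Q_N'$ with $N$ large gives such a pair, since the graded ring of $Q_N$ for the radical filtration maps onto $S(V)_Q$ in degrees less than $N$. If $V^i_Q=V'^i_Q$ are common flags, then $\gr V$ and $\gr V'$ again form a pair.

\begin{lemma}\label{lem:affine}
After translating $\rr'$ by a character, there is a linear isomorphism $\h^*=\h'^*$ that induces $K=K'$ and identifies the Weyl groups and the weights of $V$ and $V'$. In particular $\z=\z'$, $Z=Z'$ and $D=D'$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the generic point of $\h^*$, and choose $\lambda'\in\h'^*(\overline\LL)$ inducing the same embedding of $K$. The eigencharacters of the left action of $K$ on $M\otimes_K\overline\LL$ are given by the $\lambda+\mu$, and also by the $\lambda'+\mu'$. So translation by a weight $\mu$ of $V$, extended to $\overline\LL$, sends $\lambda'$ into $W'(\lambda'+\mu')$ for some $\mu'$.

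The $W'$-invariant polynomials in the Jacobian matrix $d\lambda'/d\lambda$ therefore are rational functions invariant under these translations. They are constant, since the weights span $\h^*$. Hence the Jacobian is constant, and $\lambda'$ is an invertible affine function of $\lambda$. Both Weyl groups equal $\operatorname{Gal}(\LL/K)$. The constant term is then Weyl invariant, so it is a character of $\rr'$.
\end{proof}

In the situation of \S\ref{sect:derived}, this translation amounts to composing $F$ with an automorphism of $U'$, which we do.

The commutators with $\z=\z'$ generate a finite dimensional commutative algebra of operators on $M$. The powers of its nilradical define common flags with semisimple quotients. So assume from now on that $V$ and $V'$ are semisimple.

Expand a nonzero element of $\RR'_\mu(V')$ in the basis $\tilde a$. Any nonzero coefficient $d_\mu$ satisfies $\sigma_\mu'(d)=d_\mu^{-1}\sigma_\mu(d)d_\mu$. Hence such elements $d_\mu\in D^*$ exist for all $\mu\in\Lambda$, and
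$$
\sigma_\nu(d_\mu)d_\nu=d_{\mu+\nu}\,c(\mu,\nu),\qquad c(\mu,\nu)\in\LL^* .
$$
Choose $d_\mu$ on a basis of $\Lambda$ and extend by ordered products in the sense of this formula. Since $\gr D$ is commutative and $\sigma$ acts trivially on it, all $c(\mu,\nu)$ then have leading term $1$. Let $\omega(\mu,\nu)$ be the term of degree $-1$ in $c(\mu,\nu)-c(\nu,\mu)$. It is skew, and biadditive by the cocycle identity. Define matrices
$$
\varphi_\nu\in\Hom(V'_\nu,V_\nu)\otimes\LL\qquad\text{by}\qquad \tilde a=\widetilde{\varphi_\nu(a)}\,d_\nu\quad(a\in V_\nu').
$$
Exchanging the two presentations replaces $d_\mu,c,\omega,\varphi$ by $d_\mu^{-1},c^{-1},-\omega,\varphi^{-1}$.

\begin{proposition}\label{prop:limit}
Let $p$ be an $\rr$-endomorphism of $V$, let $\bigoplus V_i'$ be a submodule of $V'$, and let $\kappa:\Lambda\to\mathbb Q$ be additive. Suppose that $p\varphi_\nu$ has degree at most $j_i-\kappa(\nu)$ on $V_i'$ for all $\nu$. Let $\f=\bigoplus_{d\geq1}\f^{(d)}$ be the free nilpotent Lie algebra of large class on $\bigoplus V_i'$. Then the terms of degree $j_i-\kappa(\nu)$ in $p\varphi_\nu$ extend to an $\LL$-linear Poisson homomorphism
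$$
\pi:\PP(\f)\longrightarrow\PP_\omega(V),
$$
which preserves weights and sends $\f^{(d)}$ into $S^d(V)\otimes\LL$.
\end{proposition}

\begin{proof}
The degree functions $v$ and $v'$ may be unrelated, so we combine them. Put $\RR'_\mu=\RR_\mu(S(V))d_\mu$, so that $S(V)_D=\bigoplus\RR_\mu'\otimes_\LL D$. Give this the tensor product filtration
$$
w(yd_\mu\cdot d)=v(y)+\kappa(\mu)+v'(d).
$$
We have $(yd_\mu)(zd_\nu)=yzd_{\mu+\nu}c(\mu,\nu)$, and $D$ commutes past $\RR'_\mu$ by $\sigma'_\mu$, which is trivial on $v'$-symbols. Hence $w$ is an algebra filtration in which commutators drop the degree by at least one. The symbols of $\bigoplus\RR'_\mu$ carry the bracket of $\PP_\omega(V)$.

By Lemma \ref{lem:structure} for $\rr'$, we have $w\le j_i$ on $pV'_i$. The map $p$ extends to an endomorphism of $S(V)_D$, so by nilpotence we get a Lie homomorphism $\rr'\ltimes\f\to S(V)_D$. A bracket of elements of $V_{i_1}',\dots,V'_{i_d}$ has $w\le1+\sum_k(j_{i_k}-1)$. Taking symbols in these degrees gives a Poisson homomorphism $S(\f)\otimes\gr_{v'}D\to\gr_wS(V)_D$. The bimodule map $\f_D\to S(V)_D$ sends $\RR'_\mu(\f)$ into $\RR'_\mu$, so we may restrict to the subalgebras of Lemma \ref{lem:dirac}.
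\end{proof}

\section{Rigidity of the Poisson limit}\label{sect:rigid}

The aim of this section is to show that, after refining the flags, the leading term of $\varphi$ is a constant isomorphism of modules. An {\it extreme} weight of a simple module is a $W$-conjugate of its highest weight.

\subsection{Extreme weights}

\begin{lemma}\label{lem:extreme}
In Proposition \ref{prop:limit}, suppose that $\f^{(1)}$ is simple and $\pi(\f^{(1)})\ne0$. Then $\pi$ is nonzero on some extreme weight vector of $\f^{(1)}$.
\end{lemma}

\begin{proof}
Let $\nu\in\Lambda\otimes\mathbb Q$ be a vertex of the convex hull of the points $\beta/d$ with $\pi(\f^{(d)}_\beta)\neq0$. Put $\f[\gamma]=\bigoplus_d\f^{(d)}_{d\nu+\gamma}$. For $\gamma\ne0$, the map $\pi$ kills $\f[\gamma]$ or $\f[-\gamma]$. Let $f$ equal $\pi$ on $\f[0]$ and zero on the other $\f[\gamma]$. Applying $\pi$ to \eqref{dirac} gives
\begin{equation}\label{vertex}
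f([a,b])=-f(e_{-\gamma}a)f(e_\gamma b)/h_\gamma\qquad(a\in\f[\gamma],\ b\in\f[-\gamma],\ \gamma\neq0),
\end{equation}
where the right side is zero if $\gamma$ is not a root.

We claim that $fe_\gamma=0$ or $fe_{-\gamma}=0$ for every root $\gamma$. Otherwise let $d_\pm$ be the largest degrees in which $fe_{\pm\gamma}\ne0$. In degree $d_++d_-$, the map $f$ is nonzero by \eqref{vertex}, and is killed by both $e_{\pm\gamma}$. So $\nu(h_\gamma)=0$. By $\mathfrak{sl}_2$-theory $d_+=d_-$, and there is $u\in\f[0]$ of this degree such that $u'=e_\gamma e_{-\gamma}u=e_{-\gamma}e_\gamma u$ has $f(u')\ne0$. Take $a=e_\gamma u$ and $b=e_{-\gamma}u$. The right side of \eqref{vertex} is nonzero. By invariance under $e_{\pm\gamma}$, the left side equals both $-f([u,u'])$ and $-f([u',u])$, so it is zero. This proves the claim.

Thus both sides of \eqref{vertex} vanish. Moreover the roots $\gamma$ with $fe_\gamma=0$ form a closed set containing one of each pair $\pm\gamma$, so they contain a positive system \cite[VI.1.7]{Bourbaki}. Choose $d$ with $f\neq0$ on $\f^{(d)}$. Consider the functionals $f([-,b])$ on $\f^{(1)}$, where $b\in\f^{(d-1)}$, or $f$ itself if $d=1$. Their span is nonzero, is stable under a Borel subalgebra, and is supported in weight $\nu$. Hence $\nu$ is extreme. Its weight space is then a line, and this line is all of $\f[0]$.
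\end{proof}

Choose a $W$-invariant Euclidean norm on $\Lambda\otimes\mathbb R$. Suppose a simple summand of $V'$ has nonzero projection to $(V_1)_Q$, where $V_1$ is a simple summand of $V$. By Proposition \ref{prop:limit} and Lemma \ref{lem:extreme}, one of its extreme weights is a weight of $V_1$. So either the two summands have the same extreme weights, or those of $V_1$ are strictly longer.

By symmetry, the filtrations of $V$ and $V'$ by the length of the highest weight are common flags. Passing to the associated graded, we may assume that
$$
V=\bigoplus V_{(i)},\qquad V'=\bigoplus V'_{(i)},\qquad (V_{(i)})_Q=(V'_{(i)})_Q,
$$
where $V_{(i)}$ and $V'_{(i)}$ are the isotypic components with given extreme weights.

The differences of weights within these components generate the root lattice. The roots are the primitive vectors of this lattice negated by a reflection. So the root systems agree, and we identify $\rr=\rr'$ by an isomorphism that is the identity on $\h$.

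\begin{lemma}\label{lem:constant}
Let $\mu$ be an extreme weight of $V_{(i)}$, and let $H\subset V_{(i)}$ and $H'\subset V'_{(i)}$ be its weight spaces. Then $\varphi_\mu|_{H'}$ is the product of an element of $\LL$ and a constant map.
\end{lemma}

\begin{proof}
We may assume $\dim H\ge2$. It suffices to show that for each $0\neq x'\in H'$ the line $\ell(\lambda)$ spanned by $\varphi_\mu(x')=\sum x_a\varphi_a(\lambda)$ is constant. Choose a positive system making $\mu$ dominant, and a compatible total order on $\Lambda$.

Write $\hat x$ for the $\mu$-component of $x$. Since $V_{(i)}=L_\mu\otimes H$ and $(L_\mu)_D$ has rank one in weight $\mu$, the element $y=\hat x'$ has the form $\sum\hat x_a\varphi_ad$ with $d\in D^*$. Let $I\subset S(V)\otimes\LL$ be the ideal generated by $L_\mu\otimes\ell(\lambda)$. The space $I\otimes_\LL D$ is stable under left multiplication by $S(V)$ and $\rr$. So it is a $\Lambda$-graded left ideal of $S(V)_D$, and it contains $y$.

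The quotient $\mathcal N$ is isomorphic to $S(V_1)_D$, where $V_1\subset V$ is obtained by replacing $H$ by a hyperplane not containing $\ell$. On $\mathcal N_\beta$ the element $y$ acts by
$$
u\longmapsto\sum\hat x_a(du)\,\varphi_a(\lambda+\beta).
$$
Reduce the vector $\sum x_a\varphi_a(\lambda+\beta)$ modulo $\ell(\lambda)$. Unless $\ell(\lambda+\beta)=\ell(\lambda)$, the operator becomes multiplication by a nonzero element of the domain $S(V_1)_D$, and is injective.

Let $\gamma$ be a dominant weight of $S^n(V)$. Some product $z$ of $n$ elements of $V'$ has a $\gamma$-component $z_\gamma$ that is nonzero in $\mathcal N$. Apply to $z$ the product of the operators $u\mapsto Cu-uC(\lambda+\beta)$ over the weights $\beta\notin W\gamma$ of $S^n(V)$. This product has coefficients in $Z$. So the new $z$ lies in the subalgebra generated by $B'$ and $V'$, where $\ad x'$ is locally nilpotent.

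The highest components of $z$ and $x'$ are now $z_\gamma$ and $y$. Hence $(\ad y)^kz_\gamma=0$ for large $k$, and so $y^kz_\gamma=0$ in $\mathcal N$. Therefore $\ell(\lambda+\gamma+j\mu)=\ell(\lambda)$ for some $j\ge0$. A rational map invariant under a translation is invariant under all its complex multiples. Taking $\gamma=\mu$ first, we see that $\ell$ is invariant under all dominant weights of $S(V)$. These span $\h^*$, because their $W$-translates are Zariski dense.
\end{proof}

\begin{proposition}\label{prop:bounded}
There are an additive function $\kappa$ and numbers $j_i$ such that, on $V'_{(i)}$, each $\varphi_\nu$ has degree $j_i-\kappa(\nu)$ and an invertible leading term $\bar\varphi_\nu$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the group generated by the $\sigma_\mu$ and the inner automorphisms $d\mapsto e^{-1}de$ of $D$. It is the same for both presentations, and preserves $v$ and $v'$. So $v(e)-v'(e)$ extends to a homomorphism $\chi:\Gamma\to\mathbb Q$ vanishing on the $\sigma_\mu$.

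Call $0\ne y\in(M_D)_\nu$ {\it pure} if $dy=y\sigma_y(d)$ for an automorphism $\sigma_y$. By Lemma \ref{lem:structure}, the pure elements are the nonzero elements of the form $y_0d$ with $y_0\in\RR'_\nu(V')$. The group $W$ acts on $D$ and $M_D$ through $\LL$, preserving $v$, $v'$ and purity. So it normalizes $\Gamma$, and by averaging we make $\chi$ invariant under $W$, without changing it on inner automorphisms.

The number $v(y)-v'(y)-\chi(\sigma_y)$ is then invariant under $W$ and under multiplication of $y$ by $D^*$. Its maximum over the pure elements of weight $\nu$ in the $i$-th component is
$$
\deg(\varphi_\nu|_{V'_{(i)}})+\kappa(\nu),\qquad\text{where }\kappa(\nu)=v(d_\nu)-\chi(\sigma_\nu').
$$
So this expression has one value $j_i$ on all the extreme weights. By Lemma \ref{lem:extreme}, applied to each simple summand, it is at most $j_i$ on all weights. By Lemma \ref{lem:constant}, the corresponding value for $\varphi^{-1}$ and $-\kappa$ on the extreme weights is $-j_i$. Hence $\deg\varphi_\nu^{-1}\le\kappa(\nu)-j_i$ for all $\nu$, and the leading terms are inverse to each other.
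\end{proof}

We now have a Poisson homomorphism $\pi:\PP(\f)\to\PP_\omega(V)$ extending $\bar\varphi$, where $\f$ is free nilpotent on $V'$. It preserves the multigrading by isotypic components. There is also one in the opposite direction, extending $\bar\varphi^{-1}$.

\subsection{Hamiltonian flows}

Let $x$ be an extreme vector of weight $\mu\ne0$ in an isotypic component of $\f^{(1)}$. The derivation $\partial=-x^{-1}\{x,-\}$ kills $x$ and moves $\lambda$ along the line $\lambda+t\mu$. On the hypersurface $x=1$ it is
\begin{equation}\label{flow}
\partial a=-[x,a]-\sum_{\mu(h_\alpha)>0}(e_{-\alpha}x)(e_\alpha a)/h_\alpha .
\end{equation}
The same applies to the abelian Lie algebra $V$.

\begin{lemma}\label{lem:curves}
Fix a root $\alpha$ with $m=\mu(h_\alpha)>0$, and put $b=e_{-\alpha}x$. Consider an integral curve of \eqref{flow} on which the terms for all other roots vanish. Then $h_\alpha b$ and all the functions
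$$
a^\natural=\sum_k\frac{s^k}{k!}\,e_\alpha^ka,\qquad s=-b/m,
$$
are polynomials in $t$. They are constant if the Lie algebra is abelian.
\end{lemma}

\begin{proof}
The operators $e_\alpha$ and $\ad x$ commute and are nilpotent. Since $e_\alpha b=mx$, the elements $(\ad x)^kb$ with $k\ge1$ are killed by $e_\alpha$, so they are polynomial in $t$. From \eqref{flow} we get
$$
\partial(h_\alpha b)=-h_\alpha[x,b],\qquad
\partial a^\natural=-[x,a]^\natural+\tfrac1m[x,b]\,(e_\alpha a)^\natural .
$$
The lemma follows by induction.
\end{proof}

Let $x'\in H'$ be an extreme vector of weight $\mu\ne0$. By Lemma \ref{lem:constant}, $\pi(x')=\rho x$ with $\rho\in\LL$ and $x\in H$. Hence $\pi\partial'=(\partial+\eta)\pi$, where $\eta$ acts in weight $\nu$ by the scalar
$$
\eta(\nu)=-\rho^{-1}\partial_\nu\rho-\omega(\mu,\nu)
$$
and $\partial_\nu$ is the directional derivative. On a generic line $\lambda+t\mu$, choose a local holomorphic function $\theta(t)\in T$ with $\frac{d}{dt}\log\theta^\nu=\eta(\nu)$. Then $\tilde\pi=\theta\pi$ intertwines $\partial'$ and $\partial$, and after rescaling $x$ it sends $x'$ to $x$. For the opposite direction, $\eta$ is replaced by $-\eta$ and $\theta$ by $\theta^{-1}$.

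\begin{lemma}\label{lem:polynomial}
The map $\tilde\varphi=\theta\bar\varphi$ and its inverse are polynomial in $t$.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $\tilde\varphi$. Choose a covector $x^*$ supported on $H$ with $x^*(x)=1$. As $\tilde\varphi$ is constant on $H'$, the covector $x'^*=x^*\tilde\varphi$ is constant. Extend it by zero on $[\f,\f]$. By \eqref{dirac} and Lemma \ref{lem:constant}, $\tilde\pi$ kills all brackets of elements of $H'$. So for reasons of weight and multidegree, $\tilde\pi(a)$ takes the value $x'^*(a)$ at the point $x^*$, for all $a\in\f$.

We linearize \eqref{flow} at these points. Let $V_0$ be the annihilator of $\C x^*+\rr x^*$, so that
$$
V=\C x\oplus\bigoplus_{\mu(h_\alpha)>0}\C e_{-\alpha}x\oplus V_0,
$$
and define $V'_0$ likewise. In the source, the linearized derivation is $-\ad x'$ on $V_0'\oplus[\f,\f]$, and it sends $h_\alpha e_{-\alpha}x'$ to $-h_\alpha[x',e_{-\alpha}x']$. So it is nilpotent on $V'_0$ and on the $h_\alpha e_{-\alpha}x'$. In the target it kills $V_0$ and the $h_\alpha e_{-\alpha}x$. Hence the matrix of $\tilde\varphi$ in these bases is polynomial.

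It remains to exclude a pole of $g(\tilde\varphi(e_{-\alpha}x'))$, where $g$ is a covector supported on the $(\mu-\alpha)$-weight space of the same isotypic component, with $g(e_{-\alpha}x)=0$. Put $m=\mu(h_\alpha)$.

If $m=1$, then $\mu-\alpha$ is extreme, so $\tilde\varphi$ is a scalar function times a constant map on this weight space. If $g\neq0$, the weight space meets $V_0'$, and the scalar function is polynomial.

If $m\ge2$, then $(\lambda+t\mu,\,x^*+g)$ is an integral curve, since all $e_{-\beta}x$ vanish on it. On its image, $e_{-\alpha}^2x'$ and all $e_{-\beta}x'$ with $\beta\ne\alpha$ vanish, by their weights. By Lemma \ref{lem:curves} the function
$$
(e_{-\alpha}^2x')^\natural=-\tfrac{m-1}{m}\,(e_{-\alpha}x')^2
$$
is polynomial there. So $g(\tilde\varphi(e_{-\alpha}x'))$ has no pole.
\end{proof}

\begin{proposition}\label{prop:rigid}
After rescaling the $d_\mu$ by elements of $\LL$, the map $\bar\varphi:V'\to V$ is a constant isomorphism of $\rr$-modules.
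\end{proposition}

\begin{proof}
(1) Let $u$ be a $T$-equivariant linear map between two tensor products of isotypic components of $V'$. Conjugating $u$ by $\bar\varphi$ gives the same result as conjugating by $\tilde\varphi$. By Lemma \ref{lem:polynomial}, this rational function of $\lambda$ is polynomial in every extreme direction. These directions span $\h^*$, so it is polynomial.

Conjugation on the space of such $u$ is homogeneous by Proposition \ref{prop:bounded}, and its inverse is also polynomial. So it is constant. Hence $\bar\varphi(\lambda_0)^{-1}\bar\varphi(\lambda)$, for fixed generic $\lambda_0$, commutes with all $u$. This means that it acts on weight spaces through a homomorphism $\Lambda\to\LL^*$.

Absorbing this homomorphism in the $d_\mu$, we make $\bar\varphi$ constant. Lemma \ref{lem:polynomial} now says that $\theta^{\pm\nu}$ is polynomial for all weights $\nu$ of $V$. So $\eta=0$ for every extreme weight $\mu$, and therefore $\omega=0$.

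(2) Identify $V'=V$ by $\bar\varphi$. Fix a root $\alpha$, and let $e,e'$ be the two actions of $e_\alpha$. We show that they are proportional.

By induction from \eqref{dirac}, $\pi(\f^{(d)})$ is contained in the span of $S^d(V)$ times products of $d-1$ factors $1/h_\beta$. Keeping only the terms with $h_\alpha^{1-d}$ gives a Poisson homomorphism for the brackets \eqref{dirac} in which only $\pm\alpha$ occur. So Lemma \ref{lem:curves} applies to all integral curves.

Choose an extreme vector $x\in H$ with $m=\mu(h_\alpha)>0$, and let $b,b'$ be its images under the two actions of $e_{-\alpha}$. For any $f\in V^*$ with $f(x)=1$ and $f(b)=0$, the curve $f\exp(-se)$, where $s=1/h_\alpha$, is integral in the target. On it
$$
-b'/m=-f(b')/m+c(f)s,\qquad\text{where } c(f)=f(eb')/m .
$$
Lemma \ref{lem:curves} in the source says that $f\exp(-se)\exp(c(f)se')$ is polynomial in $t$. It is also polynomial in $s$, so it is constant. Thus
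$$
fe^k=c(f)^k\,fe'^k\qquad\text{for all }k.
$$

Suppose the affine function $c$ is not constant. The quadratic part of this identity for $k=1$ gives $e'V\subset\C x+\C b$. But $e'V\supset H\ni eb'$, so $H=\C x$ and $c$ is constant after all. Since the covectors $f$ and $fe$ span $V^*$, we get $e=ce'$.

The two faithful actions of $\rr$ therefore differ by an automorphism fixing $\h$. It is induced by an element of $T$, which we absorb in the $d_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
Return to the original modules $V$ and $V'$. We have found common flags $V=V^0\supset\dots\supset V^q=0$ and $V'^\bullet$, and an identification of the semisimple modules $\bar V=\gr V=\gr V'$ under which $\varphi$ has leading term $1$. Repeating a term if necessary, assume $q\ge2$.

Let $X$ be a finite sum of tensor powers of $\bar V$. An endomorphism of $X_Q$ has two descriptions $u,u'$ in the space \eqref{family}, one from each presentation. Compute its matrix in the two bases formed by tensor products of the $\tilde a$. In weight $\mu$, these bases differ by the common factor $d_\mu$ and by a matrix over $\LL$ with leading term $1$. Hence
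\begin{equation}\label{symbols}
u\text{ and }u'\text{ have the same degree and the same symbol.}
\end{equation}

Give the preimage $\m^i$ of $V^i$ the weight $2(q+i)$, and let $\Fil^p\m$ be spanned by the brackets of total weight at least $p$. Then $\gr\m$ is generated by $\bar V$. The length of this filtration is bounded in terms of $\dim\m$, so we may assume $\Fil^N\m=0=\Fil^N\m'$.

The induced filtration of $Q_N$ is given by products of the ideals $J_iQ_N=J_i'Q_N$, where $J_i=\m^iU(\g_1)+J^2$. So $U(\gr\m)_Q=U(\gr\m')_Q$ in degrees less than $N$. In these degrees, the spaces of relations $I,I'\subset\bigoplus\bar V^{\otimes a}$ thus define the same sub-bimodule. Let $u$ be an $\rr$-equivariant projection onto $I$. The image of $u'$ is $I'_Q$, so \eqref{symbols} gives $I\subset I'$. By symmetry $I=I'$, and $\gr\m=\gr\m'$.
\end{proof}

\section{Deformation quantization}\label{sect:quant}

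In this section we regard the two brackets as Maurer-Cartan elements deforming the same graded Lie algebra, and compare their quantizations on modules of large highest weight.

\subsection{Quantized algebras at large highest weight}

We first recall the semisimple splitting of a Lie algebra (see \cite{AG} for the solvable case). Let $R$ be the connected reductive group with maximal torus $T$ and the roots of $\rr$, so that $\rr\subset\Lie R$. Write $\g_1=\s\ltimes\mathfrak a$ with $\mathfrak a$ the radical, and choose a Cartan subalgebra $\mathfrak c$ of $\mathfrak a^{\s}$. It maps onto $\z$.

The action of $\s$ and the generalized weight spaces of $\mathfrak c$ define an action of $R$ on $\mathfrak a$ by automorphisms. They also define one on each finite dimensional $\g_1$-module whose composition factors are $R$-modules. For $a\in\mathfrak a$ let $\bar a\in\z$ be its image. The elements $a-\bar a$ form a nilpotent ideal $\n$ of
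$$
\tilde\g=\Lie R\ltimes\mathfrak a=\Lie R\ltimes\n .
$$
The modules just mentioned are exactly the $R$-equivariant nilpotent $\n$-modules. Moreover $\n/\m=\z$, and $\g_1=\s+\{\bar a+a\mid a\in\n\}$. It therefore suffices to find an $R$-equivariant isomorphism $\n\cong\n'$ inducing the identity on $\z$.

Put $\Fil^0\tilde\g=\tilde\g$, $\Fil^1\tilde\g=\n$, and $\Fil^p\tilde\g=\Fil^p\m$ for $p\ge2$. Since $\n$ acts trivially on $\bar V$, we have $\gr\n=\z\oplus\gr\m=\gr\n'$. Choose equivariant splittings. Then $\n$ and $\n'$ become two brackets $b,b'$ on one graded $R$-module, with the same leading term.

Symmetrization quantizes them to two star products on $A=S(\n)/\Fil^N$. Let $\BB=\bigoplus\End(L)$, summed over the simple $R$-modules. The smash products give two filtered algebras
$$
\UU=(A\otimes\BB,*),\qquad\UU'=(A\otimes\BB,*').
$$
Fix Hermitian forms invariant under a maximal compact subgroup of $R$. We view $u\in A\otimes\BB$ as a family of operators $u_L:L\to A\otimes L$, and put $\|u\|=\max\|u_L\|$. Both products, and their homogeneous parts, are bounded for this norm.

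\begin{proposition}\label{prop:near}
Let $\Omega\subset\Lambda$ be finite. There are dominant weights $\lambda_k\in\Lambda$ with the following property. If $e_k$ is the unit of $\bigoplus_{\gamma\in\lambda_k+\Omega}\End(L_\gamma)$, there are filtered algebra isomorphisms
$$
\Psi_k:e_k\UU e_k\longrightarrow e_k\UU'e_k,
$$
equal to the identity on $e_k\BB$, such that $\|\gr\Psi_k-1\|\to0$.
\end{proposition}

\begin{proof}
Choose $\gamma_0$ and $a_0$ such that $\gamma_0+\Omega$ consists of weights of $\bigoplus_{a\le a_0}\bar V^{\otimes a}$. Put $X=\bigoplus_{a\le a_0+N}\bar V^{\otimes a}$. Let $u_i$, of degree $n_i$, be Kostant's basis of $(\End X\otimes B)^\rr$.

Only finitely many elements of $Z$ occur as denominators of the $u_i'$ or in our uses of Proposition \ref{prop:generic}. Choose a regular dominant $\lambda_0\in\Lambda$ at which none of their leading terms vanishes. Put $L=L_{k\lambda_0}$ and $\lambda_k=k\lambda_0+\gamma_0$. For large $k$, all simple summands $L_\gamma$ of $X\otimes L$ are generic, and $F(L_\gamma)\cong L_\gamma$.

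Choose such isomorphisms. Proposition \ref{prop:generic} (3) then gives an $R$-automorphism $\psi$ of $X\otimes L$ that conjugates $u_i$ to $u_i'$. An element of $B$ of degree $n$ has norm $O(k^n)$ on $L$. So the operators $k^{-n_i}u_i$ are bounded, and $k^{-n_i}(u_i'-u_i)\to0$ by \eqref{symbols}. Compressed to $X\otimes(\text{highest weight line})$, the operators $k^{-n_i}u_i$ converge to a basis of $\End_T(X)$. Hence they form a basis of $\End_R(X\otimes L)$ with bounded dual basis.

Thus conjugation by $\psi$ tends to the identity on this product of matrix algebras of fixed sizes. It follows that $\psi$ is a central element times $1+o(1)$. We remove the central element by rescaling the isomorphisms $F(L_\gamma)\cong L_\gamma$. The maps for tensor powers are obtained by iteration. So the resulting automorphisms of $\bar V^{\otimes a}\otimes L_\gamma$ also tend to the identity, for $a\le N$ and $\gamma\in\lambda_k+\Omega$.

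Now $F$ is an equivalence between the categories of finite dimensional modules whose composition factors occur in $X\otimes L$. The submodules $\Fil^pY$ are obtained from $Y$ by taking radicals $\n Y$, products $J_iY$ and sums. By Proposition \ref{prop:generic}, applied to $F$ and $F^{-1}$, we get an equivalence of the subcategories where $\Fil^NY=0$, and it preserves $\Fil$.

For $\gamma\in\lambda_k+\Omega$, the projective cover of $L_\gamma$ in these subcategories is $A\otimes L_\gamma$. Lift the isomorphisms $F(L_\gamma)\cong L_\gamma$ to the projective covers. This gives a natural isomorphism of $R$-modules $e_kF(Y)\cong e_kY$. The endomorphism algebras of these functors are $e_k\UU'e_k$ and $e_k\UU e_k$, so we obtain $\Psi_k$.

By Proposition \ref{prop:generic} (1) and (3), $\gr\Psi_k$ composes $u_{L_\gamma}$ with the automorphism of $A\otimes L_\gamma$ induced by the identity on $\z$ and by the above automorphisms of $\bar V^{\otimes a}\otimes L_\gamma$. So it tends to the identity.
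\end{proof}

\subsection{Projection to the Koszul dual}

The projection onto the first summand in \eqref{summand} is given on cochains by skew-symmetrizing, restricting to the Lie algebra, and applying
$$
p:U(\tilde\g)\cong S(\tilde\g)\to\tilde\g .
$$
This map is filtered and $\tilde\g$-equivariant. We replace it by one supported near a given highest weight. In geometric terms, we replace the logarithm by a Cayley map, in the spirit of \cite{KM}.

\begin{lemma}\label{lem:retraction}
There are a finite set $\Omega_0\subset\Lambda$ and, for all dominant $\lambda\in\Lambda$, filtered $\tilde\g$-equivariant maps $p_\lambda:\UU\to\tilde\g$ of uniformly bounded norm, such that:
\begin{enumerate}
\item[$(1)$] $p_\lambda$ kills $A\otimes\End(L_\gamma)$ unless $\gamma\in\lambda+\Omega_0$;
\item[$(2)$] $p_\lambda(xe)=x$ for $x\in\n$, if $e\in\BB$ is the identity on all these $L_\gamma$.
\end{enumerate}
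\end{lemma}

\begin{proof}
The map $p$ factors through $A\otimes U(\Lie R)$. So it is a formal function at $1\in R$ with values in the space of filtered maps $A\to\tilde\g$. Equivariance under $x\in\n$ reads
$$
p(g)\big(x*a-a*\mathrm{Ad}_g(x)\big)=[x,p(g)(a)].
$$
These are linear equations with coefficients in $\C[R]$. Completion is flat, so there is a regular solution with the same value at $g=1$. Averaging makes it $R$-equivariant without changing this value.

Multiply this solution by the character of $L_\lambda$ divided by $\dim L_\lambda$, and call the result $p_\lambda$. A regular function on $R$ is a finitely supported functional on $\BB$. If the original solution consists of matrix coefficients of $X_0$, then $p_\lambda$ is obtained from the action on $X_0\otimes L_\lambda$ by a normalized trace over $L_\lambda$. This gives the bound, and (1) with $\Omega_0$ the set of weights of $X_0$. Part (2) is the value at $g=1$.
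\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:third}]
By Theorem \ref{thm:first} we have $\s_0\cong\s_0'$, so it remains to compare $b$ and $b'$. Say that a multilinear map has {\it order $\ge n$} if it raises the filtration by $n$. Suppose $b'-b$ has order $\ge n$, where $n\geq1$. Then so does $*'-*$. A linear operator $\Theta$ acts on bilinear maps by
$$
(\Theta\cdot m)(u_1,u_2)=\Theta m(u_1,u_2)-m(\Theta u_1,u_2)-m(u_1,\Theta u_2).
$$

Apply Proposition \ref{prop:near} with $\Omega$ the sum of $\Omega_0$ and the set of weights of $A$. For large $k$ the eigenvalues of $\Psi_k$ are close to $1$. So $\Theta_k=\log\Psi_k$ is a filtered map of $e_k\BB$-bimodules, and $\|\gr\Theta_k\|\to0$. From $*'=\exp(\Theta_k)\cdot*$ we obtain
\begin{equation}\label{gauge}
\Theta_k\cdot*=\frac{\Theta_k}{\exp(\Theta_k)-1}\cdot(*'-*).
\end{equation}
The right side has order $\ge n$. Its part of order $n$ differs from that of $*'-*$ by a bilinear map whose norm tends to zero.

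Define a filtered $R$-equivariant map $\theta_k:\n\to\n$ by $\theta_k(x)=p_{\lambda_k}\Theta_k(e_kxe_k)$. Evaluate \eqref{gauge} on $e_kxe_k$ and $e_kye_k$, skew-symmetrize, and apply $p_{\lambda_k}$. By the choice of $\Omega$, left multiplication by $e_k$ is the identity on $A\otimes\End(L_\gamma)$ for $\gamma\in\lambda_k+\Omega_0$. So the idempotents between the factors may be dropped. By equivariance of $p_{\lambda_k}$, the left side becomes $(\theta_k\cdot b)(x,y)$. Hence
$$
\gr\theta_k\to0,\qquad\theta_k\cdot b\to b'-b\quad\text{modulo order}\ge n+1 .
$$

Consider the linear map $\theta\mapsto(\gr\theta,\ \theta\cdot b\text{ modulo order}\ge n+1)$ on filtered $R$-endomorphisms of $\n$. It is independent of $k$, and its image is closed. So there is such a $\theta$ of order $\ge1$ with $\theta\cdot b\equiv b'-b$. Then $\exp(\theta)\cdot b-b'$ has order $\ge n+1$.

Change the identification of $\n$ with $\n'$ by $\exp(\theta)$. This does not affect the associated graded, so we may repeat the argument. The filtration of $\n$ is finite, and after finitely many steps $b=b'$. The resulting isomorphism is $R$-equivariant and induces the identity on $\z$. Thus $\g_1\cong\g_1'$, and $\g\cong\g'$.
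\end{proof}

\subsection{Other ground fields}

We used that the ground field is algebraically closed when recovering $\s_0$ and $\rr$ from their root systems, and we used its absolute value in this section. Our argument does not decide whether the derived category of a real Lie algebra determines it among the real forms of its complexification. Nor does it describe an equivalence on the non-generic modules, where the spherical twists of the introduction act.

\end{document}
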